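\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\Pr}{\mathop{\bf Pr\/}}
\newcommand{\E}{\mathop{\bf E\/}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\epsilon}
\newcommand{\zo}{\{0,1\}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\len}[1]{\lVert #1\rVert}
\newcommand{\bs}{\boldsymbol}
\newcommand{\bX}{\bs X}
\newcommand{\bY}{\bs Y}
\newcommand{\bZ}{\bs Z}
\newcommand{\bG}{\bs G}
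\newcommand{\bU}{\bs U}
\newcommand{\bV}{\bs V}
\newcommand{\bS}{\bs S}

\title{Fooling Polytopes with Small Error under Product Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give pseudorandom generators for intersections and decision trees of halfspaces whose seed length is subpolynomial in the number of halfspaces and polylogarithmic in $1/\eps$. Earlier generators paid a polynomial in one of these two parameters.

Our first main result holds for every product distribution on $\R^n$, with no moment condition. It $\eps$-fools size-$s$, depth-$d$ decision trees of halfspaces with seed length
$2^{O(\sqrt{\log d\log\log d})}\cdot\polylog(ns/\eps)$.
The bound of Gopalan, O'Donnell, Wu and Zuckerman is linear in $d$. In particular, polytopes with $\poly(n)$ facets can be fooled over the Boolean cube with error $1/\poly(n)$ and seed length $n^{o(1)}$. No seed length below $n$ was known for this task.

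Our second main result is for the Gaussian distribution, where the seed length improves to $\polylog(ns/\eps)$ for trees of any depth.

Both results come from a new regularity lemma: at almost every point of a polytope, the nearly tight facets are approximately generated by a few of them.
\end{abstract}

\section{Introduction}

A \emph{halfspace} is a Boolean function ${\bf 1}[w_1x_1+\dots+w_nx_n\le\theta]$ with real coefficients; the inequality may also be strict. A \emph{$d$-facet polytope} is an intersection of at most $d$ halfspaces. Polytopes are the feasible regions of linear and integer programs, and on the Boolean cube they include all CNF formulas. They are also the building blocks of \emph{decision trees of halfspaces}, since the inputs that reach a given leaf form a polytope. The \emph{size} of such a tree is its number of leaves.

\begin{definition}
A generator $\mathcal G:\zo^r\to\R^n$ has \emph{seed length} $r$. It \emph{$\eps$-fools} a class of Boolean functions under a distribution $\mathcal D$ if every $f$ in the class satisfies
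\[
\bigl|\E_{\bX\sim\mathcal D}[f(\bX)]-\E_{\bU\sim\zo^r}[f(\mathcal G(\bU))]\bigr|\le\eps .
\]
\end{definition}

Over the cube, a random generator of seed length $O(\log(nd/\eps))$ fools all $d$-facet polytopes. Explicit constructions have come close to this bound in $d$, or in $\eps$, but not in both. The joint regime matters for applications. Small error is needed to count the solutions of an integer program when they are rare, and to take a union bound over the leaves of a tree or the gates of a circuit.

\subsection{Previous work}

\paragraph{Small error.}
Following work on one halfspace \cite{DGJSV,MZ}, Gopalan, O'Donnell, Wu and Zuckerman \cite[Theorem~1.3]{GOWZ} fooled size-$s$, depth-$d$ decision trees of halfspaces with seed length
\begin{equation}\label{eq:gowz}
O\bigl((d\log(Cds/\eps)+\log n)\log(Cds/\eps)\bigr),
\end{equation}
under product distributions with normalized fourth moments at most $C$. Gopalan, Kane and Meka \cite{GKM} obtained the nearly optimal $\tilde O(\log(n/\eps))$ for one halfspace. Multiplying out their Fourier expansions gives $\tilde O(d\log n+\log(1/\eps))$ for any function of $d$ halfspaces on the cube. Combining them with an approximating polynomial for AND gives $\sqrt d\cdot\polylog(nd/\eps)$ for intersections. Kabanets et al.\ \cite{KKLMO} fooled intersections with seed length $O(n^{1/2}d^{1/4}\log n\log(n/\eps))$.

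\paragraph{Many facets.}
Building on \cite{HKM,ST}, O'Donnell, Servedio and Tan \cite{OST} fooled $d$-facet polytopes over the cube with seed length $\poly(\log d,1/\eps)\log n$. Qin, Yao, Zhao and Zhou \cite{QYZZ} recently extended this to thresholds of halfspaces. In Gaussian space, Chattopadhyay, De and Servedio \cite{CDS} achieved $O(\log n)+\poly(\log d,1/\eps)$. These analyses give up on the points near the boundary of the polytope, which is the source of the factor $\poly(1/\eps)$.

None of the above bounds is nontrivial when $d=n^2$ and $\eps=1/n$.

\subsection{Our Results}

\subsubsection{Arbitrary product distributions}

We reduce the dependence on $d$ in \eqref{eq:gowz} to $d^{o(1)}$ and remove the moment condition.

\begin{theorem}\label{thm:main}
For every product distribution on $\R^n$ there is an explicit generator that $\eps$-fools size-$s$, depth-$d$ decision trees of halfspaces with seed length
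\[
2^{O(\sqrt{\log d\log\log d})}\cdot\polylog(ns/\eps).
\]
In particular it $\eps$-fools $d$-facet polytopes with seed length $d^{o(1)}\cdot\polylog(n/\eps)$.
\end{theorem}

The implied constants are absolute. The generator runs in time polynomial in $n$ and the seed length, given access to the quantile functions of the coordinates.

Trying all seeds estimates the fraction of solutions of a $\zo$-integer program with $\poly(n)$ constraints, to within $\pm1/\poly(n)$, in deterministic time $2^{n^{o(1)}}$. The small error also gives a lower bound for $\mathsf{OR}\circ\mathsf{AND}\circ\mathsf{THR}$ circuits.

\begin{corollary}\label{cor:lb}
There are $c>0$ and a language in $\mathsf{coNP}$ whose length-$n$ strings, for large $n$, are not a union of $2^{n^c}$ polytopes with $n^{c\log n/\log\log n}$ facets each.
\end{corollary}

\subsubsection{The Gaussian distribution}

In Gaussian space the seed length is polylogarithmic in every parameter.

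\begin{theorem}\label{thm:gauss}
There is an explicit generator that $\eps$-fools size-$s$ decision trees of halfspaces, of any depth, under $N(0,1)^n$ with seed length $\polylog(ns/\eps)$. In particular it $\eps$-fools $d$-facet polytopes with seed length $\polylog(nd/\eps)$.
\end{theorem}

We do not know whether Theorem~\ref{thm:gauss} holds on the cube. The exponents of the logarithms have not been optimized, so \cite{GOWZ,GKM} remain better for small $d$, and \cite{OST,CDS} for constant $\eps$. The results of \cite{GOWZ} also cover all monotone functions of $d$ halfspaces. For that class a linear dependence on $d$ cannot be avoided (see \cite{OST}).

\paragraph{Notation:}
Random variables are bold, and $X[j]$ is the $j$th coordinate of a vector $X$. We write $\log=\log_2$, $e(x)=e^{2\pi ix}$, and $\gamma$ for standard Gaussian measure. The norm $\len{\cdot}$ is Euclidean. On the torus $\T^n=\R^n/\Z^n$ it is the norm of the representative in $(-\frac12,\frac12]^n$. We assume $d\ge4$ and $\eps\le1/2$, and put $d^\star=2^{\sqrt{\log d\log\log d}}$. Note that $d^\star\ge\log d$.

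\paragraph{Organization:}
Section~\ref{sec:over} outlines the proofs, and Section~\ref{sec:cert} defines certificates and collects known tools. The regularity lemmas are proved in Sections~\ref{sec:cube} and~\ref{sec:gauss}. The generator is described in Section~\ref{sec:gen} and analyzed in Section~\ref{sec:analysis}. Section~\ref{sec:disc} completes the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:foolgauss} that of Theorem~\ref{thm:gauss}.

\section{Overview of the main results}\label{sec:over}

\subsection{One-sided error for polytopes suffices}

Say that $\bY$ \emph{$\eps$-covers} $d$-facet polytopes under the law of $\bX$ if $\Pr[\bY\in P]\ge\Pr[\bX\in P]-\eps$ for every such polytope $P$.

\begin{proposition}\label{prop:onesided}
If $\bY$ $(\eps/s)$-covers $d$-facet polytopes, then it $\eps$-fools size-$s$, depth-$d$ decision trees of halfspaces.
\end{proposition}
\begin{proof}
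Sum the inequality over the accepting leaves, and then over the rejecting leaves.
\end{proof}

A similar reduction is used in \cite{GOWZ}. After it, the analysis has three steps.
\begin{enumerate}
\item Show that almost every point of a polytope has a short \emph{certificate}.
\item Show that a polytope with short certificates is fooled when a small fraction of its inputs is made pseudorandom.
\item Repeat until all inputs are pseudorandom, following Ajtai and Wigderson \cite{AW} and Gopalan et al.\ \cite{GMRTV}.
\end{enumerate}

\subsection{Certificates}

The regularity lemma of \cite{GOWZ} sets aside a fixed set of variables whose size grows with $d$. We instead set aside a few \emph{linear forms}, and let them depend on the point $X$. In Gaussian space, a certificate for $X$ is a small set of facet normals such that the distance from each normal to their span is not much larger than the slack of that facet at $X$. Once the values of these forms are known, a small perturbation of $X$ is unlikely to cross any facet. Points very close to the boundary can have certificates, so we need not discard them.

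On the cube we measure distance on the torus. This handles large weights and arithmetic structure together. To find certificates, we split the variables into blocks and condition on a few linear forms in each block. An entropy argument then shows that any given facet is rarely tight. Moreover, the tight facets lie in a small \emph{container} that has a short description. We fix the container and recurse inside it. Each round shrinks the set of facets by a factor $r$, at the cost of about $r$ times as many forms and a factor $\log^2d$ in the entropy. Balancing these costs gives $d^\star$.

The entropy argument is related to correlation rounding \cite{BRS} and the satisfiability coding lemma \cite{PPZ}. The use of containers goes back to Kleitman and Winston \cite{KW}. Their description is a variant of Chang's lemma \cite{Chang}, proved by boosting as in \cite{TTV}, and the passage to the torus follows the method of Hal\'asz \cite{Halasz}.

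In Gaussian space we use convexity instead. The centroid of a polytope always has a certificate. We prove that shrinking a polytope slightly toward its centroid keeps half of its measure, even when that measure is tiny. What is left over is a union of polytopes, and we recurse on those. The shrinking lemma is a relative-error counterpart of the bounds on Gaussian surface area \cite{Nazarov} and on total convex influence \cite{DNS}.

\subsection{From certificates to pseudorandomness}

We build a procedure in the style of H{\aa}stad's canonical decision tree \cite{Hastad}. It repeatedly asks for the value of the first facet that it cannot yet verify. A pigeonhole argument shows that it stops quickly on every point that has a certificate. Each of its runs is described by a CNF formula together with a system of linear equations, and we fool such events by combining \cite{Bazzi} with \cite{GKM}.

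\section{Certificates and Tools}\label{sec:cert}

An \emph{integer polytope with modulus $M$} is a set
\[
P=\{X\in\zo^n: W_i\cdot X\le\theta_i\text{ for all }i\in[d]\},\qquad W_i\in\Z^n,\ \theta_i\in\Z,
\]
where $M\ge2$ is a power of $2$ with $M\ge12\len{W_i}_1$ for all $i$. The \emph{slack} of facet $i$ is $\sigma_i(X)=\theta_i-W_i\cdot X$. For $A\subseteq[d]$, let $\gen A$ be the subgroup of $\T^n$ generated by the vectors $W_a/M$ with $a\in A$. It has at most $M^{|A|}$ elements.

\begin{definition}\label{def:cert}
A \emph{$(k,h)$-certificate} for $X\in P$ is a set $A\subseteq[d]$ with $|A|\le k$ such that
\[
\dist(\xi W_i,\gen A)\le h\qquad\text{for all $i\in[d]$ and all $\xi\in\tfrac1M\Z$ with }0\le\xi\le\frac1{3(\sigma_i(X)+1)} .
\]
We call $P$ \emph{$(k,h,\eps)$-certified} if at most $\eps2^n$ of its points have no $(k,h)$-certificate.
\end{definition}

We always take $k,h\ge1$, with $k$ an integer. A \emph{Fourier shape} is a function $\prod_jf_j(X[j])$ on $\zo^n$, where the $f_j$ are complex and $|f_j|\le1$. Fourier shapes are closed under products, restrictions and shifts.

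\begin{fact}\label{fact:cube}
The following hold on $\zo^n$ under the uniform distribution.
\begin{enumerate}
\item \cite{GKM} An explicit generator with seed length $\tilde O(\log(n/\delta))$ preserves the expectation of every Fourier shape to within $\delta$.
\item \cite{Bazzi} For every CNF $f$ with $m$ clauses there is a real polynomial $q\le f$ of degree $O(\log^2(m/\delta))$ with $\E[f-q]\le\delta$.
\item \cite{DDFS} Every halfspace agrees, on all but a $\delta$ fraction of the cube, with a halfspace whose weights are integers of magnitude at most $\sqrt n\,(1/\delta)^{O(\log^2(1/\delta))}$.
\item Every halfspace is a linear combination of Fourier shapes whose coefficients have total absolute value $O(n^2)$.
\end{enumerate}
\end{fact}

The last item is the argument of \cite{GKM}: the weights can be taken to be integers of size $2^{O(n\log n)}$ \cite{Muroga}, and an interval in $\Z_N$ has Fourier $\ell_1$ norm $O(\log N)$.

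\begin{fact}\label{fact:gauss}
Let $\bG\sim\gamma$.
\begin{enumerate}
\item \cite{Talagrand} If $\gamma(Q)\ge e^{-K}$ and $\bU$ has law $\gamma$ conditioned on $Q$, there is a coupling with $\E\len{\bG-\bU}^2\le2K$.
\item \cite{Prekopa} For convex $Q,Q'$ and $0\le t\le1$, we have $\gamma((1-t)Q+tQ')\ge\gamma(Q)^{1-t}\gamma(Q')^t$.
\item (See \cite{Goldstein}.) A normalized sum of $N$ independent random signs can be coupled with a standard Gaussian so that their expected distance is $O(1/\sqrt N)$.
\end{enumerate}
\end{fact}

\section{A Regularity Lemma over the Cube}\label{sec:cube}

\begin{theorem}\label{thm:cube}
Every $d$-facet integer polytope with modulus $M$ is $(k,h,\eps)$-certified with $k,h\le\poly(d^\star,\log(M/\eps))$.
\end{theorem}

\subsection{Describing the tests that a dense set avoids}

\begin{lemma}\label{lem:cover}
Let $\Omega$ be a finite set, let $\phi_1,\dots,\phi_d:\Omega\to\zo$, and let $K\ge1$. There is a family $\mathcal F$ of at most $(2d+1)^{512K}$ subsets of $[d]$ with the following property. If $\nu$ is uniform on a subset of $\Omega$ of density at least $e^{-K}$, then some $F\in\mathcal F$ satisfies
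\[
\{i:\textstyle\E_\nu[\phi_i]=0\}\subseteq F\subseteq\{i:\E_\nu[\phi_i]\le1/16\}.
\]
\end{lemma}
\begin{proof}
Start with $\mu$ uniform on $\Omega$, so that $\mathrm{KL}(\nu\|\mu)\le K$. While some $\psi\in\{\pm\phi_1,\dots,\pm\phi_d\}$ has $\E_\nu[\psi]-\E_\mu[\psi]>1/32$, replace $\mu$ by the distribution proportional to $e^{\psi/8}\mu$. By Hoeffding's lemma, this lowers $\mathrm{KL}(\nu\|\mu)$ by
\[
\textstyle\frac18\E_\nu[\psi]-\ln\E_\mu[e^{\psi/8}]\ge\frac1{256}-\frac1{512}=\frac1{512}.
\]
So there are at most $512K$ updates, and there are at most $(2d+1)^{512K}$ possibilities for the final $\mu$. Take $F=\{i:\E_\mu[\phi_i]\le1/32\}$.
\end{proof}

\subsection{Containers for the tight facets}

In this subsection $\Omega=\Omega_1\times\dots\times\Omega_B$ is any finite product set. We are given functions $\ell_{i,b}:\Omega_b\to\Z$, each taking at most $M$ values, and we put $\sigma_i(X)=\theta_i-\sum_b\ell_{i,b}(X_b)$. An \emph{$A$-cell} is a nonempty subset of $\Omega$ obtained by fixing the value of $\ell_{a,b}$ for all $a\in A$ and $b\in[B]$. Every cell is again a product set.

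\begin{lemma}\label{lem:container}
Let $K\ge\ln(8d)$, $B\ge256K$, $r\ge1$ and $I\subseteq[d]$. Let $D\subseteq\Omega$ have density at least $e^{-K}$, and suppose all slacks are nonnegative on $D$. Then there are
\begin{itemize}
\item a set $A\subseteq[d]$ with $|A|=O(rK\log d)$,
\item an $A$-cell $\Omega'$ of density at least $\frac14e^{-K}M^{-B|A|}$ in $\Omega$,
\item a set $D'\subseteq D\cap\Omega'$ of density at least $e^{-c_0K\log^2d}$ in $\Omega'$, where $c_0\ge1$ is absolute, and
\item a set $I'\subseteq I$ with $|I'|\le|I|/r$,
\end{itemize}
with the following property. For all $X\in D'$ and $i\in I\setminus I'$ there are a block $b$ and an interval of length at most $\sigma_i(X)$ that contains the value of $\ell_{i,b}$ on at least $3/4$ of $\Omega'_b$.
\end{lemma}

\begin{proof}
Consider any $A$ and any $A$-cell $\Omega'$. With probabilities taken over $\Omega'_b$, let $l_{i,b}$ be the least integer with $\Pr[\ell_{i,b}\le l_{i,b}]\ge1/8$, and let $u_{i,b}$ be the greatest integer with $\Pr[\ell_{i,b}\ge u_{i,b}]\ge1/8$. The interval $[l_{i,b},u_{i,b}]$ has probability at least $3/4$.

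The \emph{$b$-line} through $X\in D$ consists of the points in the cell of $X$ that agree with $X$ outside block $b$. Let $\rho_b(X)$ be the density of $D$ in this line. Among the points of $D$ on the line, let $\alpha_{i,b}(X)$ be the fraction with $\ell_{i,b}\ge u_{i,b}$. Let $\bX$ be uniform on $D$ and let $\bs b$ be uniform on $[B]$. The $b$-lines are disjoint, so
\begin{equation}\label{eq:lines}
\E[1/\rho_b(\bX)]\le|\Omega|/|D|\le e^K .
\end{equation}

\emph{Choosing $A$.} Put $\Phi(A)=\E[\ln(1/\rho_{\bs b}(\bX))]$. By \eqref{eq:lines} and Jensen's inequality, $0\le\Phi(A)\le K$. Adding $i$ to $A$ splits each $b$-line according to the value of $\ell_{i,b}$. Hence $\Phi(A)-\Phi(A\cup\{i\})$ is the expected KL divergence of the law of $\ell_{i,\bs b}$ on the points of $D$ in the line from its law on the whole line. When $\alpha_{i,b}\le1/16$, these laws are at total variation distance at least $1/16$. Pinsker's inequality gives
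\[
\Phi(A)-\Phi(A\cup\{i\})\ge\tfrac1{128}\Pr[\alpha_{i,\bs b}(\bX)\le1/16].
\]
Let $y=\lceil16\ln(8d)\rceil$. Adding facets greedily to the empty set, we reach a set $A$ of size at most $1024yrK$ such that
\begin{equation}\label{eq:rare}
\Pr[\alpha_{i,\bs b}(\bX)\le1/16]\le\frac1{8yr}\qquad\text{for every }i .
\end{equation}

\emph{Choosing blocks.} Pick $\bs b_1,\dots,\bs b_y\in[B]$ independently and uniformly. We claim that, with probability at least $1/2$, all of the following hold.
\begin{enumerate}
\item[(i)] For every $i$, some $b\in\{\bs b_1,\dots,\bs b_y\}$ is \emph{low} for $i$, meaning that $\ell_{i,b}(\bX_b)\le l_{i,b}$.
\item[(ii)] $\rho_{\bs b_t}(\bX)\ge e^{-K}/(8y)$ for every $t$.
\item[(iii)] At most $|I|/r$ facets $i\in I$ have $\alpha_{i,\bs b_t}(\bX)\le1/16$ for some $t$.
\end{enumerate}
By Markov's inequality with \eqref{eq:lines} and \eqref{eq:rare}, each of (ii) and (iii) fails with probability at most $1/8$. For (i), first consider a uniform point of $\Omega$. Given its cell, its blocks are independent, and each is low for $i$ with probability at least $1/8$. By Hoeffding's inequality, fewer than $B/16$ blocks are low with probability at most $e^{-B/128}\le e^{-2K}$. So for $\bX$, this happens for some $i$ with probability at most $de^{-K}\le1/8$. Otherwise (i) fails with probability at most $d(15/16)^y\le1/8$. This proves the claim. Fix $b_1,\dots,b_y$ so that at least half of the points of $D$ satisfy (i)--(iii), and call these points \emph{good}.

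\emph{Choosing the cell and the container.} There are at most $M^{B|A|}$ cells. Those of density less than $\frac14e^{-K}M^{-B|A|}$ contain at most $|D|/4$ points in total. Among the other cells, there is therefore one, $\Omega'$, in which the good points have density at least $e^{-K}/4$.

For each $t$, apply Lemma~\ref{lem:cover} to $\Omega'_{b_t}$, with the tests ${\bf 1}[\ell_{i,b_t}\ge u_{i,b_t}]$ and the parameter $K+\ln(8y)$. By (ii), every good $X\in\Omega'$ receives sets $F_1,\dots,F_y$ with
\[
\{i:\alpha_{i,b_t}(X)=0\}\subseteq F_t\subseteq\{i:\alpha_{i,b_t}(X)\le1/16\}.
\]
There are at most $e^{O(K\log^2d)}$ such tuples. Let $D'$ be the set of good points in $\Omega'$ that receive the most frequent tuple, and let $I'=I\cap\bigcup_tF_t$. By (iii), $|I'|\le|I|/r$.

Finally, let $X\in D'$ and $i\in I\setminus I'$. By (i), some $b=b_t$ is low for $i$. Since $i\notin F_t$, the $b$-line through $X$ contains a point $X'\in D$ with $\ell_{i,b}(X'_b)\ge u_{i,b}$. Therefore
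\[
0\le\sigma_i(X')=\sigma_i(X)+\ell_{i,b}(X_b)-\ell_{i,b}(X'_b)\le\sigma_i(X)-(u_{i,b}-l_{i,b}),
\]
and $[l_{i,b},u_{i,b}]$ is the required interval.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cube}}

Set
\[
J=\bigl\lceil\sqrt{\log d/\log\log d}\,\bigr\rceil,\quad r=(2d)^{1/J},\quad K_t=(c_0\log^2d)^t\ln(8d/\eps),\quad B=\lceil256K_J\rceil .
\]
Let $k=O(JrK_J\log d)$ be $J$ times the bound on $|A|$ in Lemma~\ref{lem:container} for $K=K_J$. Let
\[
q=J(K_J+2)+Bk\ln M,\qquad h^2=8B\bigl(q+3+\ln B+(k+1)\ln(dM)\bigr).
\]
Both $k$ and $h$ are $\poly(d^\star,\log(M/\eps))$.

We first choose the blocks. At most $(dM)^{k+1}$ vectors $V$ belong to some $\gen A$ with $|A|\le k+1$. Partition $[n]$ at random into $T_1,\dots,T_B$. If $\len V>h$, the Chernoff bound gives $\len{V_{T_b}}^2>h^2/(2B)$ except with probability $e^{-h^2/(8B)}$. By a union bound, we can fix a partition such that, for all of these $V$ and all $b$,
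\begin{equation}\label{eq:blocks}
\len{V_{T_b}}^2\le q+3\quad\Longrightarrow\quad\len V\le h .
\end{equation}
View the cube as $\prod_b\zo^{T_b}$, and let $\ell_{i,b}$ be the part of $W_i\cdot X$ that comes from $T_b$.

Suppose the set $D$ of points of $P$ with no $(k,h)$-certificate has density greater than $\eps$. Apply Lemma~\ref{lem:container} $J$ times, with parameters $K_0,\dots,K_{J-1}$. Start from the cube, $D$ and $I=[d]$, and apply each round to the output $(\Omega',D',I')$ of the round before. The last $I'$ has size at most $d/r^J<1$, so it is empty. Let $X\in D$ belong to the last $D'$, and let $A$ be the union of the $J$ sets of facets chosen. Then $|A|\le k$, and every cell along the way has density at least $e^{-q}$ in the cube. We show that $A$ is a certificate for $X$, which is a contradiction.

Fix $i$ and $\xi$ as in Definition~\ref{def:cert}. Facet $i$ leaves $I$ in some round. That round gives a block $b$ and a set $\Omega'_b\subseteq\zo^{T_b}$, of density at least $e^{-q}$, on $3/4$ of which $\ell_{i,b}$ lies in an interval of length at most $\sigma_i(X)$. On that part, $e(\xi\ell_{i,b})$ lies in an arc of length at most $2\pi/3$. Hence its mean over $\Omega'_b$ has modulus at least $\frac34\cdot\frac12-\frac14=\frac18$. For uniform $\bY\in\zo^{T_b}$, this says that
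\[
\bigl|\E[{\bf 1}_{\Omega'_b}(\bY)\,e(\xi\ell_{i,b}(\bY))]\bigr|\ge e^{-q}/8 .
\]
The set $\Omega'_b$ is defined by equations $\ell_{a,b}=z_a$, for $a$ in a subset of $A$. Since $|\ell_{a,b}-z_a|<M$, its indicator is the average of $e(\sum_a\chi_a(\ell_{a,b}-z_a))$ over all choices of $\chi_a\in\frac1M\Z/\Z$. So some $V\in\xi W_i+\gen A$ satisfies
\[
e^{-q}/8\le\bigl|\E[e(V_{T_b}\cdot\bY)]\bigr|=\prod_{j\in T_b}|\cos(\pi V[j])|\le e^{-\len{V_{T_b}}^2}.
\]
By \eqref{eq:blocks}, $\len V\le h$. Thus $\dist(\xi W_i,\gen A)\le h$. \qed

\section{A Regularity Lemma in Gaussian Space}\label{sec:gauss}

In this section $P=\{X\in\R^n:W_i\cdot X\le\theta_i\text{ for all }i\in[d]\}$ has nonzero real normals $W_i$. Slacks are defined as before, and $\spn(A)$ is the real span of $\{W_a:a\in A\}$.

\begin{theorem}\label{thm:gaussreg}
There are $k,h\le\polylog(d/\eps)$ such that, outside a set of Gaussian measure $\eps$, every $X\in P$ has a set $A\subseteq[d]$ with $|A|\le k$ and
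\[
\dist(W_i,\spn(A))\le h\,\sigma_i(X)\qquad\text{for all }i\in[d].
\]
\end{theorem}

\subsection{Shrinking a polytope}

For a closed polytope $Q$ with $\gamma(Q)>0$, let $C=\E[\bG\mid\bG\in Q]$ be its Gaussian centroid, and let $Q_t=(1-t)Q+tC$.

\begin{lemma}\label{lem:shrink}
Suppose $Q$ has $m$ facets and $\gamma(Q)\ge e^{-K}$, where $K\ge\ln(4m)$. Then $\gamma(Q_\delta)\ge\gamma(Q)/2$ for $\delta=c_1/K^4$, where $c_1>0$ is absolute.
\end{lemma}

\begin{proof}
Let $\lambda=\ln(4m)$ and $\eta=1/(8\lambda)$. Couple $\bG$ and $\bU$ as in Fact~\ref{fact:gauss}(1). This also gives $\len C^2\le2K$.

Let $\Pi$ be the nearest-point map onto $Q_\eta$, and let $\bV=\bG-\Pi(\bG)$. Let $\bs N$ be the span of the normals that are tight at $\Pi(\bG)$, and let $\bs r=\dim\bs N$. Then $\bV\in\bs N$. The map $X\mapsto X-\Pi(X)$ is Lipschitz and piecewise affine, and its Jacobian at $\bG$ is almost surely the orthogonal projector onto $\bs N$. Gaussian integration by parts gives
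\[
\E[\bV\cdot\bG]=\E[\bs r].
\]

\emph{The dimension is controlled by the displacement.} Put $\Delta=\E\len{\bV}^2$. For a fixed subspace $N$ of dimension $r$, we have $\E[\exp(\len{\mathrm{proj}_N\bG}^2/4)]=2^{r/2}$. At most $m^r$ such subspaces can occur as $\bs N$. Hence
\[
\E\bigl[\exp(\len{\mathrm{proj}_{\bs N}\bG}^2/4-\lambda\bs r)\bigr]\le\sum_{r\ge0}(\sqrt2/4)^r<2 ,
\]
and Jensen's inequality gives $\E\len{\mathrm{proj}_{\bs N}\bG}^2\le4\lambda(\E[\bs r]+1)$. By Cauchy--Schwarz,
\[
\E[\bs r]\le\sqrt{4\lambda\Delta(\E[\bs r]+1)}\le2\lambda\Delta+\tfrac12(\E[\bs r]+1),\qquad\text{so}\qquad\E[\bs r]\le4\lambda\Delta+1 .
\]

\emph{The displacement is small.} The point $\bU'=(1-\eta)\bU+\eta C$ lies in $Q_\eta$, so $\bV\cdot(\bU'-\Pi(\bG))\le0$. Therefore
\[
\len{\bV}^2\le\bV\cdot(\bG-\bU')=(1-\eta)\,\bV\cdot(\bG-\bU)-\eta\,\bV\cdot C+\eta\,\bV\cdot\bG .
\]
Taking expectations,
\[
\Delta\le\sqrt{2K\Delta}+\eta(4\lambda\Delta+1)=\sqrt{2K\Delta}+\Delta/2+\eta .
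\]
It follows that $\Delta=O(K)$ and $\E[\bs r]=O(K^2)$.

\emph{A smaller copy of $Q$ is not too rare.} Suppose a facet hyperplane of $Q$ is at distance $x$ from $C$. By Markov's inequality, half of the measure of $Q$ lies within $2x$ of that hyperplane. This slab has measure at most $x$, so $x\ge e^{-K}/2$. Consequently, every point within $\zeta=\eta e^{-K}/4$ of $Q_\eta$ lies in $Q_{\eta/2}$.

With probability at least $1/2$, we have $\len{\bV}^2=O(K)$ and $\bs r=O(K^2)$. The possible values of $\bV$ in this event lie in $m^{O(K^2)}$ subspaces of dimension $O(K^2)$, so they have a $\zeta$-net of size $e^{O(K^3)}$. Some net point $V_0$, with $\len{V_0}^2=O(K)$, is therefore within $\zeta$ of $\bV$ with probability $e^{-O(K^3)}$. When this happens, $\bG-V_0\in Q_{\eta/2}$. By Cauchy--Schwarz,
\[
e^{-O(K^3)}\le\Pr[\bG-V_0\in Q_{\eta/2}]\le e^{\len{V_0}^2/2}\sqrt{\gamma(Q_{\eta/2})},
\]
so $\gamma(Q_{\eta/2})\ge e^{-O(K^3)}$.

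\emph{Interpolation.} We have $Q_{t\eta/2}=(1-t)Q+tQ_{\eta/2}$. Fact~\ref{fact:gauss}(2) gives $\gamma(Q_{t\eta/2})\ge\gamma(Q)e^{-O(tK^3)}$. Take $t$ to be a small constant times $K^{-3}$, and use $\eta\ge1/(8K)$.
\end{proof}

\subsection{Certificates at centroids}

\begin{lemma}\label{lem:centroid}
Let $Q\subseteq P$ have $\gamma(Q)\ge e^{-K}$ and centroid $C$, and let $k=\lceil K\rceil+1$. There is a set $A$ with $|A|<k$ and $\dist(W_i,\spn(A))\le3k\,\sigma_i(C)$ for all $i$.
\end{lemma}
\begin{proof}
Start with $A=\emptyset$, and keep adding a facet that violates the inequality. Suppose we add $k$ facets $i_1,\dots,i_k$. By Markov's inequality and a union bound, half of the measure of $Q$ satisfies $0\le\sigma_{i_t}\le2k\,\sigma_{i_t}(C)$ for all $t$. Given the earlier forms, $W_{i_t}\cdot\bG$ is Gaussian with standard deviation greater than $3k\,\sigma_{i_t}(C)$. So this event has measure at most $(2/(3\sqrt{2\pi}))^k\le e^{-k}<e^{-K}/2$, a contradiction.
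\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gaussreg}]
A \emph{box} is a subset of $P$ obtained by restricting each $W_i\cdot X$ to a closed interval. It has at most $2d$ facets. Let $R=\lceil\log(2/\eps)\rceil$ and $K=\ln(2(2d)^{R+1}/\eps)$, and let $\delta=c_1/K^4$.

Start with the box $P$, and perform $R$ rounds. In each round, discard the current boxes of measure less than $e^{-K}$. From every other box $Q$, remove $Q_\delta$. Split $Q\setminus Q_\delta$ according to the first constraint of $Q_\delta$ that fails. Up to null sets, this gives at most $2d$ disjoint boxes, which go on to the next round.

By Lemma~\ref{lem:shrink}, each round at least halves the total measure of the current boxes. So at most $\eps/2$ remains at the end. At most $(2d)^{R+1}$ boxes ever appear, so at most $\eps/2$ is discarded. Every other point $X$ of $P$ lies in some removed set $Q_\delta$, and hence has $\sigma_i(X)\ge\delta\sigma_i(C)$ for all $i$, where $C$ is the centroid of $Q$. Lemma~\ref{lem:centroid} gives the theorem with $k=O(K)$ and $h=3k/\delta=O(K^5)$.
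\end{proof}

\section{The Generator}\label{sec:gen}

Call a random bit string \emph{$\kappa$-pseudorandom} if it is $\kappa$-wise independent and uniform, and it fools Fourier shapes with error $2^{-\kappa}$. The XOR of a $\kappa$-wise independent string with an independent output of Fact~\ref{fact:cube}(1) has both properties. Its seed length is $\poly(\kappa,\log n)$.

Given $n,d,M,k,h$ and an error parameter $\delta$, put
\begin{equation}\label{eq:params}
t=k\log M,\qquad h'=(t+1)h,\qquad v=2\bigl\lceil\log((dM)^{t+1}/\delta)\bigr\rceil .
\end{equation}
Let $p$ be the largest power of $2$ that is at most $1/(576\,v\,h'^2)$. Let $\kappa\ge v$ be a sufficiently large polynomial in $k$, $h$ and $\log(ndM/\delta)$.

A \emph{round} consists of a $\kappa$-pseudorandom $\bZ\in\zo^n$ and an independent random set $\bS\subseteq[n]$. The indicators of $\bS$ are $v$-wise independent and have mean $p$. The generator runs $R=\lceil\ln(2n/\eps)/p\rceil$ independent rounds. Coordinate $j$ takes its value from the first round with $j\in\bS$, and is $0$ if there is no such round.

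\begin{theorem}\label{thm:cubegen}
For a suitable choice of parameters, the generator $\eps$-covers $d$-facet polytopes with arbitrary real weights under the uniform distribution on $\zo^n$. Its seed length is $\poly(d^\star,\log(n/\eps))$.
\end{theorem}

\section{Analyzing the Generator}\label{sec:analysis}

Throughout this section $\bX$ is uniform on $\zo^n$, and $\bX^{S\leftarrow\bZ}$ is obtained from $\bX$ by replacing its coordinates in $S$ with those of $\bZ$.

\subsection{CNFs with linear equations}

\begin{lemma}\label{lem:cnf}
Let $f$ be a CNF with $m$ clauses, and let $g$ be the indicator of a system of integer linear equations. If $\bZ$ is $\kappa$-pseudorandom and $\kappa$ is a large enough multiple of $\log^2(m/\beta)\log(n+1)$, then $\E[fg(\bZ)]\ge\E[fg(\bX)]-\beta$.
\end{lemma}
\begin{proof}
Take $q\le f$ from Fact~\ref{fact:cube}(2), with error $\beta/2$. Since $\E|q|\le2$, the Fourier coefficients of $q$ have total absolute value at most $2(n+1)^{\deg q}$. The identity ${\bf 1}[z=0]=\int_0^1e(\chi z)\,d\chi$, for $z\in\Z$, shows that $g$ is an average of Fourier shapes. Using $0\le g\le1$,
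\[
\E[fg(\bZ)]\ge\E[qg(\bZ)]\ge\E[qg(\bX)]-2(n+1)^{\deg q}2^{-\kappa}\ge\E[fg(\bX)]-\beta .\qedhere
\]
\end{proof}

\subsection{One round for certified polytopes}

Fix an integer polytope $P$ with modulus $M$. Let $\mathcal V$ be the set of vectors $V$ with $\len V\le h'$ that belong to some $\gen A$ with $|A|\le t+1$. We represent them in $(-\frac12,\frac12]^n$. Then $|\mathcal V|\le(dM)^{t+1}\le\delta2^v$.

The \emph{head} of $V\in\mathcal V$ is $H(V)=\{j:|V[j]|>1/(24v)\}$. It has at most $(24vh')^2$ elements. Call $S\subseteq[n]$ \emph{thin} if
\[
\sum_{j\in S\setminus H(V)}V[j]^2\le\frac1{144v}\qquad\text{for all }V\in\mathcal V .
\]

\begin{lemma}\label{lem:thin}
The set $\bS$ is thin with probability at least $1-\delta$.
\end{lemma}
\begin{proof}
For a fixed $V$, the sum has $v$-wise independent terms in $[0,(24v)^{-2}]$ and mean at most $ph'^2$. Expand its $v$th power and sum over one index at a time. New indices contribute at most $ph'^2$, and repeated indices contribute at most $v(24v)^{-2}$. So the $v$th moment is at most $(288v)^{-v}$. Apply Markov's inequality and a union bound over $\mathcal V$.
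\end{proof}

\begin{proposition}\label{prop:round}
If $P$ is $(k,h,\delta)$-certified and $S$ is thin, then
\[
\Pr[\bX^{S\leftarrow\bZ}\in P]\ge\Pr[\bX\in P]-4\delta .
\]
\end{proposition}

\begin{proof}
Let $\err_V(X)=\sum_{j\in S\setminus H(V)}V[j](X[j]-\frac12)$. Call $X$ \emph{typical} if $|\err_V(X)|\le1/12$ for all $V\in\mathcal V$. By Khintchine's inequality, the $v$th moment of $\err_V$ is at most $24^{-v}$ under any $v$-wise independent distribution. So each of $\bX$ and $\bX^{S\leftarrow\bZ}$ is typical with probability at least $1-\delta$.

\emph{The procedure.} We describe a procedure that sees all of $X$ outside $S$. It maintains a set $A$ of facets, initially empty, for which it has queried the value of $W_a\cdot X$.

Call $\xi\in\{\frac12,\frac14,\dots,\frac1M\}$ \emph{known for $i$} if $\dist(\xi W_i,\gen A)\le h'$. In that case fix a decomposition $\xi W_i=U+V$ in $\T^n$, with $U\in\gen A$ and $V\in\mathcal V$, and define
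\[
\beta_{i,\xi}=U\cdot X+V\cdot X-\err_V(X)\pmod 1 .
\]
This number depends only on the queried values, the bits outside $S$, and the bits in $H(V)$. If $X$ is typical, it is within $1/12$ of $\xi W_i\cdot X$ modulo $1$.

A \emph{witness} for $i$ is an integer $z$ with $\theta_i<z\le\len{W_i}_1$ such that $\xi z$ is within $1/12$ of $\beta_{i,\xi}$ modulo $1$ for every known $\xi$. The procedure accepts if no facet has a witness. Otherwise, if it has already made $t$ queries, it rejects. Otherwise it queries the first facet that has a witness, and repeats.

\emph{A typical $X\notin P$ is rejected.} If $X$ violates facet $i$, then $z=W_i\cdot X$ is a witness at every step.

\emph{A typical $X\in P$ with a certificate $A^*$ is accepted.} Suppose $i$ has a witness $z$, and put $\Delta=z-W_i\cdot X$. Then $\sigma_i(X)+1\le\Delta\le M/6$. Choose the power of two $\xi$ with $1/6<\xi\Delta\le1/3$. It satisfies $1/M<\xi\le1/(3(\sigma_i(X)+1))$. If $\xi$ were known for $i$, then $\xi\Delta$ would be within $1/6$ of an integer, which it is not. So $\xi W_i$ is at distance greater than $h'$ from $\gen A$, but at distance at most $h$ from $\gen{A^*}$.

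If the procedure rejects, we obtain in this way vectors $V_1,\dots,V_{t+1}$, one from each step. Each $V_l$ is at distance greater than $h'$ from the group generated by $V_1,\dots,V_{l-1}$, and within $h$ of some $U_l\in\gen{A^*}$. Since $2^{t+1}>M^k\ge|\gen{A^*}|$, two different subsets of the $U_l$ have the same sum. So there are $c_l\in\{-1,0,1\}$, not all zero, with $\len{\sum_lc_lV_l}\le(t+1)h=h'$. The largest $l$ with $c_l\ne0$ gives a contradiction.

\emph{The procedure is fooled.} Fix the bits outside $S$. A run is described by its list of queries and answers, and there are at most $(dM+1)^t$ such lists. The inputs that produce a given accepting run are described by the linear equations for its answers, together with at most $d(t+1)$ conditions saying that a facet does or does not have a witness at some step. Once the answers are substituted, each condition depends on at most $w=(24vh')^2\log M$ bits. So the conditions form a CNF with at most $d(t+1)2^w$ clauses. Apply Lemma~\ref{lem:cnf} with $\beta=\delta/(dM+1)^t$, which our choice of $\kappa$ allows, and sum over the accepting runs. Altogether,
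\[
\Pr[\bX^{S\leftarrow\bZ}\in P]\ge\Pr[\bX^{S\leftarrow\bZ}\text{ is accepted}]-\delta\ge\Pr[\bX\text{ is accepted}]-2\delta\ge\Pr[\bX\in P]-4\delta .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cubegen}}

Let $\delta=\eps/(16n)$, and let $P$ be any $d$-facet polytope. By Fact~\ref{fact:cube}(3), each of its halfspaces $f_i$ is $(\delta/d)$-close to a halfspace $f'_i$, where the $f'_i$ define an integer polytope $P'$ whose modulus satisfies $\log M=O(\log^3(nd/\delta))$. Theorem~\ref{thm:cube} shows that $P'$ is $(k,h,\delta)$-certified with $k,h\le\poly(d^\star,\log(n/\eps))$. We use these parameters in Section~\ref{sec:gen}. They do not depend on $P$, and they give the stated seed length. If $R>n$ we simply output $n$ random bits, so assume $R\le n$.

By Fact~\ref{fact:cube}(4), the function $f_i+f'_i-2f_if'_i$ is a combination of Fourier shapes of total weight $O(n^4)$. So $f_i$ and $f'_i$ disagree on $\bX^{\bS\leftarrow\bZ}$ with probability at most $\delta/d+O(n^4)2^{-\kappa}\le2\delta/d$. Together with Lemma~\ref{lem:thin} and Proposition~\ref{prop:round}, this gives
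\[
\Pr[\bX^{\bS\leftarrow\bZ}\in P]\ge\Pr[\bX^{\bS\leftarrow\bZ}\in P']-2\delta\ge\Pr[\bX\in P']-7\delta\ge\Pr[\bX\in P]-8\delta .
\]

Let $\bX_l$ be the string obtained by running $l$ rounds and filling the unassigned coordinates uniformly. Conditioned on the first $l-1$ rounds, membership in $P$ is a $d$-facet polytope in the remaining coordinates. Hence $\Pr[\bX_l\in P]\ge\Pr[\bX_{l-1}\in P]-8\delta$. The output equals $\bX_R$ except with probability $n(1-p)^R\le\eps/2$. The total loss is at most $8\delta R+\eps/2\le\eps$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:lb}]
Apply Theorem~\ref{thm:cubegen} with $d=n^{c\log n/\log\log n}$ and $\eps=2^{-n^c-2}$. The seed length is $n^{O(\sqrt c)}$, which is less than $n-1$ if $c$ is small. The strings outside the range of the generator form a language in $\mathsf{coNP}$ of density at least $1/2$. Every $d$-facet polytope contained in this language has density at most $\eps$. So at least $2^{n^c+1}$ of them are needed to cover it.
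\end{proof}

\section{Discretizing the distribution}\label{sec:disc}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write the $j$th coordinate as $F_j(\bs u_j)$, where the $\bs u_j$ are independent and uniform on $(0,1)$ and $F_j$ is the nondecreasing quantile function. Let $\eps'=\eps/s$ and $a=\lceil\log(2dn/\eps')\rceil$. Divide $(0,1)$ into $2^a$ equal intervals, and replace each $\bs u_j$ in turn by the midpoint of its interval.

As in the discretization of \cite{GOWZ}, we use monotonicity. With the other coordinates fixed, a halfspace is a monotone Boolean function of $u_j$. So it is constant on all but at most one of the intervals. The replacements therefore change membership in a $d$-facet polytope with probability at most $dn2^{-a}\le\eps'/2$.

The resulting point is a function of $a$ independent uniform strings in $\zo^n$, where the $l$th string holds the $l$th binary digit of every coordinate. Fix all of these strings except one. Each $F_j(u_j)$ is then a function of a single bit, and hence an affine function of that bit. So a $d$-facet polytope in $\R^n$ becomes a $d$-facet polytope in the remaining string.

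Replace the $a$ strings, one at a time, by independent outputs of Theorem~\ref{thm:cubegen} with error $\eps'/(2a)$. The result $\eps'$-covers $d$-facet polytopes, with seed length $\poly(d^\star,\log(ns/\eps))$. Proposition~\ref{prop:onesided} completes the proof.
\end{proof}

\section{Fooling the Gaussian distribution}\label{sec:foolgauss}

We approximate each Gaussian coordinate by a sum of random signs, and then apply Proposition~\ref{prop:round} with the better certificates of Section~\ref{sec:gauss}.

\begin{lemma}\label{lem:gaussround}
There are $p\ge1/\polylog(nd/\delta)$ and an explicit random vector $\bY\in\R^n$, with seed length $\polylog(nd/\delta)$, such that every closed $d$-facet polytope $Q$ satisfies
\[
\Pr\bigl[\sqrt{1-p}\,\bG+\sqrt p\,\bY\in Q\bigr]\ge\gamma(Q)-6\delta ,
\]
where $\bG\sim\gamma$ is independent of $\bY$.
\end{lemma}

\begin{proof}
We may assume that $Q=\{X:W_i\cdot X\le\theta_i\text{ for all }i\}$ with $\len{W_i}=1$. Let $\zeta=\delta/(100d)$, and let $N=\poly(nd/\delta)$ be a large enough power of $2$. For $X\in\zo^{n\times N}$, define $\Sigma(X)\in\R^n$ by
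\[
\Sigma(X)[j]=N^{-1/2}\sum_l(2X[j,l]-1).
\]
Let $\bX$ be uniform on $\zo^{n\times N}$. By Fact~\ref{fact:gauss}(3) and Markov's inequality, we can couple it with a Gaussian $\bG'$ so that $\len{\Sigma(\bX)-\bG'}\le\zeta$ except with probability $\delta/4$.

Let $L=\lceil n\sqrt N/\zeta\rceil$, and round each $W_i$ to a nearest $W'_i\in L^{-1}\Z^n$. Then $\frac12\le\len{W'_i}\le2$, and $|(W_i-W'_i)\cdot\Sigma(X)|\le\zeta$ for every $X$. Define
\[
Q'=\{X\in\R^n:W'_i\cdot X\le\theta_i-2\zeta\text{ for all }i\},\qquad P=\Sigma^{-1}(Q').
\]
Then $P$ is an integer polytope with weights $\hat W_i[j,l]=LW'_i[j]$ and modulus $M=\poly(nd/\delta)$. If $X\in P$, then every point within $\zeta$ of $\Sigma(X)$ lies in $Q$. Conversely, if $\Sigma(X)$ is within $\zeta$ of a point whose slacks in $Q$ are all at least $4\zeta$, then $X\in P$. Hence $\Pr[\bX\in P]\ge\gamma(Q)-\delta$.

\emph{$P$ is certified.} Write $\sigma'_i$ for slacks in $Q'$, and $\hat\sigma_i$ for the integer slacks in $P$. Take $k_0,h_0$ from Theorem~\ref{thm:gaussreg}, applied to $Q'$ with error $\delta/4$. Except with probability $\delta$, three things hold: $\len{\Sigma(\bX)-\bG'}\le\zeta$, every $|\sigma'_i(\bG')|$ exceeds $4\zeta$, and $\bG'$ avoids the exceptional set of that theorem. If in addition $\bX\in P$, then $\bG'\in Q'$ and
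\[
\hat\sigma_i(\bX)+1\ge\tfrac12L\sqrt N\,\sigma'_i(\Sigma(\bX))\ge\tfrac14L\sqrt N\,\sigma'_i(\bG').
\]
Let $A$ be the set that Theorem~\ref{thm:gaussreg} gives for $\bG'$. The map $W'_i\mapsto\hat W_i$ multiplies distances by $L\sqrt N$. So $\hat W_i$ is within $4h_0(\hat\sigma_i(\bX)+1)$ of the real span of $\{\hat W_a:a\in A\}$. For $\xi$ as in Definition~\ref{def:cert}, the vector $\xi\hat W_i$ is thus within $2h_0$ of this span. Rounding the coefficients to multiples of $1/M$ adds at most $k_0$ to the distance. Hence $P$ is $(k_0,2h_0+k_0,\delta)$-certified.

\emph{The vector $\bY$.} Take $p$ and $\kappa$ from Section~\ref{sec:gen} for these parameters. Both $1/p$ and $\kappa$ are $\polylog(nd/\delta)$, and $pN$ is an integer when $N$ is large enough. Let $S=[n]\times[pN]$. Every $V\in\mathcal V$ is constant on each row of $[n]\times[N]$, so $\len{V_S}^2=p\len V^2\le ph'^2$. Thus $S$ is thin. Let $\bZ$ be $\kappa$-pseudorandom, and put
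\[
\bY[j]=(pN)^{-1/2}\sum_{l\le pN}(2\bZ[j,l]-1).
\]
Proposition~\ref{prop:round} gives $\Pr[\bX^{S\leftarrow\bZ}\in P]\ge\gamma(Q)-5\delta$. Now $\Sigma(\bX^{S\leftarrow\bZ})$ is $\sqrt p\,\bY$ plus the contribution of the bits outside $S$. By Fact~\ref{fact:gauss}(3) again, that contribution can be coupled with $\sqrt{1-p}\,\bG$ to within $\zeta$, independently of $\bZ$, except with probability $\delta$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
A tree of size $s$ has depth at most $s$. By Proposition~\ref{prop:onesided}, it is enough to $\eps$-cover $d$-facet polytopes with seed length $\polylog(nd/\eps)$.

Let $\delta=c(\eps/(nd))^2$ for a small constant $c$, and take independent copies $\bY_0,\bY_1,\dots$ of the vector in Lemma~\ref{lem:gaussround}. Following Kane \cite{Kane}, we combine them with geometrically decreasing weights:
\[
\bY^*=\sum_{l<R}\sqrt p\,(1-p)^{l/2}\,\bY_l .
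\]
Here $R=O(p^{-1}\log(nd/\eps))$ is chosen so that $\len{(1-p)^{R/2}\bG}<\eps/(4d)$ with probability at least $1-\eps/4$. Since $R=\polylog(nd/\delta)$, we have $6\delta R\le\eps/2$ when $c$ is small. The seed length is $\polylog(nd/\eps)$.

Given $Q$, let $Q^-$ be the closed polytope obtained by moving each facet inward by $\eps/(4d)$. Then $\gamma(Q^-)\ge\gamma(Q)-\eps/4$. Polytopes are closed under translation and scaling, so we can apply Lemma~\ref{lem:gaussround} $R$ times, conditioning each time on the earlier $\bY_l$. This gives
\[
\Pr\bigl[\bY^*+(1-p)^{R/2}\bG\in Q^-\bigr]\ge\gamma(Q^-)-\eps/2 .
\]
When this event holds and the Gaussian term has norm less than $\eps/(4d)$, the point $\bY^*$ lies in the interior of $Q$. Therefore $\Pr[\bY^*\in Q]\ge\gamma(Q)-\eps$.
\end{proof}

\end{document}
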